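# Moduli of algebra objects and the module categories of small quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the simple commutative algebras in a braided finite tensor category are the points of a projective variety. The same follows for the indecomposable exact module categories over any finite tensor category. Semisimplicity is not assumed.

We apply this to the small quantum group $u_q(\mathfrak g)$ of an arbitrary simple Lie algebra, under mild conditions on the order of $q$. The simple commutative algebras in its representation category form a disjoint union of flag varieties. From this we obtain all exact module categories over $u_q(\mathfrak g)$, in terms of generalized Belavin–Drinfeld data.

## 1. Algebras and boundary categories

Fuchs and Schweigert [FS] proposed to describe a conformal field theory by an algebra $A$ in the representation category $\mathcal C$ of its chiral algebra, and its boundary conditions by the category $\mathcal C_A$ of $A$-modules. Commutative algebras correspond to extensions of the chiral algebra. The basic problem is then to classify the algebras. They also suggested that moduli of theories should come from deformations of algebras, and that the approach should not depend on semisimplicity.

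A complex fusion category has only finitely many indecomposable semisimple module categories, by Ocneanu rigidity [EGNO]. Listing them is hard. For Wess–Zumino–Witten categories, the published classifications cover small rank or level, or need extra hypotheses [Ga, EK].

Without semisimplicity the appropriate notion is that of an exact module category [EO], and finiteness fails. Continuous families occur for Taft algebras and supergroups [EO], and for $u_q(\mathfrak{sl}_2)$, where the classification is known [Mo, NSS]. In higher rank one knows fibre functors attached to Belavin–Drinfeld triples [EN, Ne] and results on braided autoequivalences [DEN]. We know of no classification in higher rank, and of no general theorem on the shape of such families.

Our first result shows that Ocneanu's finiteness becomes projectivity. Varieties are allowed to be reducible.

**Theorem A.** *Let $k$ be an algebraically closed field.*

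*(i) The simple commutative algebras in a braided finite tensor category $\mathcal B$ over $k$ have a projective coarse moduli space $\mathcal M(\mathcal B)$. Its points are their isomorphism classes.*

*(ii) The equivalence classes of indecomposable exact module categories over a finite tensor category $\mathcal C$ are the points of a union of connected components of $\mathcal M(Z(\mathcal C))$.*

Now let $\mathfrak g$ be a complex simple Lie algebra with adjoint group $G$, root lattice $Q$ and simple roots $\alpha_i$. Normalize the form so that short roots have $(\alpha,\alpha)=2$. Let $q$ be a primitive $\ell$-th root of unity, where

$$\ell>7 \text{ is prime to all principal minors of the matrix } \big((\alpha_i,\alpha_j)\big). \tag{1.1}$$

Every prime $\ell>\max(7,\operatorname{rank}\mathfrak g+1)$ qualifies. Call $(J,\Lambda)$ an *admissible pair* if $J$ is a set of simple roots and $\Lambda\subset Q/\ell Q$ is a subgroup orthogonal to itself and to $J$. Write $P_J\subset G$ for the standard parabolic subgroup, and $G_J$ for the adjoint group with simple roots $J$.

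**Theorem B.** *As a $G$-variety,*
$$\mathcal M(\operatorname{Rep}u_q(\mathfrak g))=\coprod_{(J,\Lambda)\ \mathrm{admissible}}G/P_J .$$
*The base point of each component is the algebra coinduced from the group algebra $\mathbb C\Lambda$ along the parabolic subalgebra of type $J$.*

**Theorem C.** *The equivalence classes of indecomposable exact module categories over $\operatorname{Rep}u_q(\mathfrak g)$ are in bijection with the following data:*

1. *admissible pairs $(J_1,\Lambda_1)$ and $(J_2,\Lambda_2)$;*
2. *an isometry $\tau:\Lambda_1^\perp/\Lambda_1\to\Lambda_2^\perp/\Lambda_2$ mapping $J_1$ onto $J_2$;*
3. *points $x_1\in G/P_{J_1}$ and $x_2\in G/P_{J_2}$;*
4. *an element of a $G_{J_2}$-torsor determined by the preceding data.*

Theorem C is a quantum counterpart of Karolinsky's classification of Lagrangian subalgebras of $\mathfrak g\oplus\mathfrak g$ [Ka], whose geometry was studied by Evens and Lu [EL].

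The proof of Theorem A uses King's form of geometric invariant theory [Ki]. The main observation is that a commutative algebra is stable exactly when it has no non-zero nilpotent ideal. By a theorem of Coulembier, Stroiński and Tubbenhauer [CST], this means that it is exact. Projectivity then makes Borel's fixed point theorem available, and Theorem B reduces to finding the fixed points and bounding their tangent spaces.

Sections 2 and 3 contain the general theory. Section 4 introduces the quantum groups, and sections 5 and 6 prove Theorems B and C. Section 7 returns to conformal field theory.

## 2. Algebras in finite tensor categories

We follow the conventions of [EGNO]. Algebras are non-zero. For subobjects $X,Y$ of an algebra $A$, we write $XY$ for the image of $X\otimes Y$ under the product.

**Definition 2.1.** (i) An algebra is *simple* if it has no proper non-zero ideal. It is *exact* if $P\otimes M$ is a projective module for every projective object $P$ and every module $M$.

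(ii) For a commutative algebra $A$ in a braided category $\mathcal B$, the category of local modules is denoted by $\mathcal B_A^0$.

(iii) A simple commutative algebra in a non-degenerate braided category $\mathcal B$ is *Lagrangian* if $\operatorname{FPdim}(A)^2=\operatorname{FPdim}\mathcal B$.

We use three known results.

**(F1)** [CST, EO] An algebra in a finite tensor category is exact iff it has no non-zero nilpotent ideal, iff it is a finite product of simple algebras. The indecomposable exact module categories are the categories $\mathcal C_A$ with $A$ simple.

**(F2)** [SY] If $A$ is simple and commutative, then $\mathcal B_A$ is a finite tensor category of dimension $\operatorname{FPdim}\mathcal B/\operatorname{FPdim}A$. If $\mathcal B$ is non-degenerate, then so is $\mathcal B_A^0$, and
$$\operatorname{FPdim}\mathcal B_A^0=\frac{\operatorname{FPdim}\mathcal B}{\operatorname{FPdim}(A)^2},\qquad Z(\mathcal B_A)\simeq\mathcal B\boxtimes(\mathcal B_A^0)^{\rm rev}.$$

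**(F3)** [BN, SY] Let $F:\mathcal C\to\mathcal D$ be a surjective tensor functor with right adjoint $F^r$. Then $F^r(\mathbf 1)$ is a commutative algebra in $Z(\mathcal C)$. Its half-braiding is the unique one compatible with the counit $FF^r(\mathbf 1)\to\mathbf 1$, and $F$ is equivalent to its free module functor. If $\mathcal C$ is braided and $F$ is central, then $F^r(\mathbf 1)$ is a simple commutative algebra in $\mathcal C$.

**Remark 2.2.** Let $A$ be commutative.

1. We have $XY=YX$ for all subobjects. Hence a nilpotent subobject generates a nilpotent ideal.
2. If $A$ is simple, every non-zero element of $\operatorname{Hom}(\mathbf 1,A)$ is invertible, so $A$ is haploid. If $A$ is exact, $\dim\operatorname{Hom}(\mathbf 1,A)$ is therefore the number of its simple factors.

For fusion categories the next two statements are in [DMNO] and [DNO]. We include proofs for finite tensor categories.

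**Proposition 2.3.** *Indecomposable exact module categories over $\mathcal C$, up to equivalence, are in bijection with Lagrangian algebras in $Z(\mathcal C)$, up to isomorphism.*

*Proof.* Let $\mathcal N=\mathcal C_a$ with $a$ simple, and let $\mathcal D$ be the category of $a$-bimodules. The functor $Y\mapsto Y\otimes a$ gives $Z(\mathcal C)\simeq Z(\mathcal D)$, and $\operatorname{FPdim}\mathcal D=\operatorname{FPdim}\mathcal C$ [EO]. By (F3), the functor $Z(\mathcal C)\to\mathcal D$ yields a Lagrangian algebra $Z(\mathcal N)$.

This is the full centre of $a$ [Da]. By adjunction, algebra maps $Y\to Z(\mathcal N)$ correspond to algebra maps $Y\to a$ in $\mathcal C$ that commute with $a$ through the half-braiding of $Y$.

Given a Lagrangian algebra $A$, choose a simple quotient algebra $a$ of $A$ in $\mathcal C$. The quotient map commutes with $a$, since it is an epimorphism and $A$ is commutative. We obtain an algebra map $A\to Z(\mathcal C_a)$. It is injective because $A$ is simple, and it is an isomorphism by dimension.

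If $Z(\mathcal N)\cong Z(\mathcal N')$, then (F3) identifies the two bimodule categories $\mathcal D$ and $\mathcal D'$ compatibly with the functors from $Z(\mathcal C)$. Thus $\mathcal N$ and $\mathcal N'$ are invertible $\mathcal C$-$\mathcal D$-bimodule categories inducing the same equivalence of centres. They are equivalent because $\operatorname{BrPic}(\mathcal C)\to\operatorname{Aut}^{\rm br}Z(\mathcal C)$ is injective [DN, Theorem 4.1]. ✓

**Proposition 2.4.** *If $\mathcal B$ is non-degenerate, its indecomposable exact module categories correspond to triples $(A_1,A_2,\varphi)$. Here $A_1,A_2$ are simple commutative algebras in $\mathcal B$ and $\varphi:\mathcal B^0_{A_1}\to\mathcal B^0_{A_2}$ is a braided equivalence. Triples are taken up to isomorphisms of $A_1$, $A_2$ and $\varphi$.*

*Proof.* Let $A$ be a Lagrangian algebra in $Z(\mathcal B)\simeq\mathcal B\boxtimes\mathcal B^{\rm rev}$. Let $A_1\boxtimes\mathbf 1$ and $\mathbf 1\boxtimes A_2$ be its largest subobjects lying in the two factors. They are haploid subalgebras without nilpotent subobjects, so they are simple.

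Put $\mathcal B_i=\mathcal B^0_{A_i}$. As an algebra over $A_1\boxtimes A_2$, the algebra $A$ is Lagrangian in $\mathcal B_1\boxtimes\mathcal B_2^{\rm rev}$. Let $\mathcal D$ be its category of modules there, and let $F_i:\mathcal B_i\to\mathcal D$ be the free module functors.

The maximality of $A_i$ gives $F_i^r(\mathbf 1)=\mathbf 1$. By (F3), $F_i$ is an equivalence onto a tensor subcategory. Since
$$(\operatorname{FPdim}\mathcal D)^2=\operatorname{FPdim}\mathcal B_1\cdot\operatorname{FPdim}\mathcal B_2 ,$$
both $F_i$ are equivalences. Their lifts to $Z(\mathcal D)$ centralize each other, so $\varphi=F_2^{-1}F_1$ is braided.

Conversely, apply (F3) to the central functor $X\boxtimes Y\mapsto\varphi(X)\otimes Y$. This produces a Lagrangian algebra from a triple, and the two constructions are mutually inverse. ✓

## 3. The moduli space

Fix a projective generator $\Pi$ of a braided finite tensor category $\mathcal B$, and put
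$$\mathsf E=\operatorname{End}(\Pi),\qquad \mathsf N=\operatorname{Hom}(\Pi,\Pi\otimes\Pi),\qquad \omega=\operatorname{Hom}(\Pi,-).$$
The functor $\omega$ identifies $\mathcal B$ with finite-dimensional right $\mathsf E$-modules. By right exactness,
$$\omega(X\otimes Y)\cong(\omega X\otimes\omega Y)\otimes_{\mathsf E\otimes\mathsf E}\mathsf N .$$
An algebra $A$ with $\omega A=V=k^d$ is thus given by three linear maps
$$V\otimes\mathsf E\to V,\qquad \omega(\mathbf 1)\to V,\qquad V\otimes V\otimes\mathsf N\to V. \tag{3.1}$$

The module axioms, the linearity and balancing of the last two maps, unitality, associativity and commutativity are polynomial conditions on (3.1). They define an affine scheme $X_d$ with an action of $GL(V)$. The orbits are the isomorphism classes of commutative algebras, and the stabilizers are their automorphism groups.

A *family* over a scheme $Y$ is a sheaf of $\mathsf E\otimes\mathcal O_Y$-modules, locally free over $\mathcal O_Y$, with such an algebra structure. By Morita invariance this notion does not depend on $\Pi$.

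We linearize the action by the character $\det^{-1}$. King's criterion [Ki, Proposition 2.5] concerns the one-parameter subgroups $\lambda$ for which $\lim_{t\to0}\lambda(t)x$ exists. A point $x$ is semistable iff $\langle\det^{-1},\lambda\rangle\ge0$ for all of them. It is stable iff equality holds only for trivial $\lambda$.

**Lemma 3.1.** *A point of $X_d$ is semistable iff it is stable, iff the corresponding algebra is exact.*

*Proof.* Let $\lambda(t)$ act by $t^j$ on $V_j$. The limit exists iff the three maps (3.1) respect the filtration $V_{\ge j}$. Equivalently, $V_{\ge j}=\omega(A^j)$ for a decreasing filtration of $A$ by subobjects with
$$\mathbf 1\subset A^0,\qquad A^iA^j\subset A^{i+j}. \tag{3.2}$$
Every finite filtration satisfying (3.2) arises in this way. The limit is the associated graded algebra, and
$$\langle{\det}^{-1},\lambda\rangle=-\sum_j j\dim V_j .$$

The subobject $A^1$ is nilpotent. If $A$ is exact, then $A^1=0$ by Remark 2.2. Only indices $j\le0$ occur, so the pairing is positive unless $\lambda$ is trivial.

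If $A$ is not exact, it has a nilpotent ideal $\mathfrak n\neq0$. The filtration with $A^0=A$ and $A^j=\mathfrak n^j$ for $j>0$ gives a negative pairing. ✓

**Lemma 3.2.** *The algebra $k[X_d]^{GL(V)}$ is finite-dimensional.*

*Proof.* The filtration $A^0=\mathbf 1\subset A^{-1}=A$ degenerates $A$ to $\mathbf 1\oplus A/\mathbf 1$, with zero product on the second summand. A composition series of $A/\mathbf 1$ degenerates this further to an algebra of the same form whose underlying object is semisimple. For given $d$ there are finitely many such algebras. So there are finitely many closed orbits, and the affine quotient is finite. ✓

**Lemma 3.3.** *The simple algebras form an open and closed subset of the stable locus.*

*Proof.* By Remark 2.2 they are singled out by $\dim\operatorname{Hom}(\mathbf 1,A)=1$, which is an open condition. For closedness it suffices to show that a product decomposition of the special fibre of a family over $k[[t]]$ lifts.

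Work modulo $t^n$, and let $J_1,J_2$ be the inverse images of the two factors. Then $J_1+J_2$ is the whole algebra and $(J_1J_2)^n=0$. By commutativity, $J_1^n+J_2^n$ is again the whole algebra, and $J_1^n\cap J_2^n\subset J_1^nJ_2^n=0$.

Hence the idempotent in $\operatorname{Hom}(\mathbf 1,A)$ lifts modulo $t^n$. Lifts of idempotents in a commutative ring are unique, so these lifts converge to a non-trivial idempotent of the family. ✓

*Proof of Theorem A.* By Lemma 3.1, the stable locus has a geometric quotient that is projective over $\operatorname{Spec}k[X_d]^{GL(V)}$. By Lemma 3.2 it is projective. As in [Ki, §5], it is a coarse moduli space for families of exact commutative algebras.

By Lemma 3.3 the simple algebras form a union of connected components. Only finitely many $d$ contribute, because (F2) gives $\operatorname{FPdim}A\le\operatorname{FPdim}\mathcal B$. Let $\mathcal M(\mathcal B)$ be the union of these components, with its reduced structure. This proves (i).

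The composition multiplicities of $A$ are ranks of idempotents of $\mathsf E$ acting on $V$, so they are locally constant. Hence so is $\operatorname{FPdim}A$, and (ii) follows from Proposition 2.3. ✓

**Remark 3.4.** Stability also shows that a simple commutative algebra has finitely many automorphisms. The moduli property shows that braided equivalences induce isomorphisms of moduli spaces.

## 4. Small quantum groups

From now on $k=\mathbb C$, and (1.1) is in force. In particular $\ell$ is odd, and it is prime to $3$ for $G_2$. We will need that

$$\ell\nmid(\nu,\nu)\quad\text{if }\nu\ne0\text{ is a root or a sum of two roots.} \tag{4.1}$$

Indeed $(\nu,\nu)/2\le8$ except for $G_2$, where $(\nu,\nu)/2\in\{1,3,4,7,9,12\}$.

### 4.1. The categories

We must treat Levi factors along with $\mathfrak g$ itself. Let $I$ be a set of simple roots, with root system $\Phi_I$, lattice $Q_I$ and Lie algebra $\mathfrak g_I$. Let $\Gamma$ be a finite $\mathbb Z/\ell$-module with a non-degenerate symmetric $\mathbb Z/\ell$-valued form, containing $Q_I/\ell Q_I$ with its form. By (1.1), $\Gamma=Q_I/\ell Q_I\oplus\Gamma'$ orthogonally. Put
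$$u=u(\Gamma,I)=u_q(\mathfrak g_I)\otimes\mathbb C\Gamma',\qquad \mathcal B(\Gamma,I)=\operatorname{Rep}u .$$
The algebra $u$ is generated by $K_\gamma$ ($\gamma\in\Gamma$) and $E_i,F_i$ ($i\in I$). With $K_i=K_{\alpha_i}$,
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i .$$
A vector has *weight* $\lambda\in\Gamma$ if $K_\gamma$ acts on it by $q^{(\lambda,\gamma)}$. The word *degree* refers to the $Q_I$-grading of $u$, and to compatible gradings of modules.

The following facts are standard [Lu1, Lu2, Ja, AS].

**(Q1)** Multiplication gives $u\cong u^-\otimes\mathbb C\Gamma\otimes u^+$, with $\dim u^\pm=\ell^{|\Phi_I^+|}$. The category $\mathcal B(\Gamma,I)$ is non-degenerate braided. Its $R$-matrix is $\sum_{\nu\ge0}R_\nu$, where $R_\nu\in u^{\le0}_{-\nu}\otimes u^{\ge0}_\nu$, and $R_0$ acts on weight vectors by $q^{(\lambda,\mu)}$.

**(Q2)** There are skew derivations $r_i,r_i'$ of $u^-$ with $r_ir_j'=r_j'r_i$ and
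$$(q_i-q_i^{-1})[E_i,x]=K_i\,r_i(x)-r_i'(x)K_i^{-1},\qquad q_i=q^{(\alpha_i,\alpha_i)/2}.$$
A homogeneous element of non-zero degree that is killed by all $r_i$, or by all $r_i'$, is zero.

**(Q3)** The solutions of $\Delta x=x\otimes1+K_\gamma\otimes x$ are spanned by $1-K_\gamma$ and, if $\gamma=\alpha_i$, by $E_i$ and $F_iK_i$.

### 4.2. Parabolic algebras

For $J\subset I$, let $\mathfrak p_J\subset u$ be the Hopf subalgebra generated by $u^{\ge0}$ and the $F_j$ with $j\in J$. It has $u(\Gamma,J)$ as a quotient. For a $\mathfrak p_J$-module $X$ put
$$\operatorname{Coind}_JX=\operatorname{Hom}_{\mathfrak p_J}(u,X),\qquad (yf)(x)=f(xy).$$

**Definition 4.1.** Let $(J,\Lambda)$ be admissible, meaning that the subgroup $\Lambda\subset\Gamma$ is orthogonal to itself and to $J$. Let $\mathfrak p_J$ act on $\mathbb C\Lambda$ through its weight grading, with the $E_i$ and $F_j$ acting by zero. We set
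$$A(J,\Lambda)=\operatorname{Coind}_J\mathbb C\Lambda .$$

We regard $A(J,\Lambda)$ as a subalgebra of $u^*$. A functional has degree $\nu$ if it is supported on $u_{-\nu}$. For any $\lambda\in\Gamma$, the module $M_\lambda=\operatorname{Coind}_\emptyset\mathbb C_\lambda\subset u^*$ has non-negative degrees. Its degree zero part is spanned by an element $e_\lambda$ with $e_\lambda(1)=1$, and $e_\lambda e_\mu=e_{\lambda+\mu}$. Put $\Psi_J=\Phi_I^+\setminus\Phi_J^+$.

**Proposition 4.2.** *(i) $A=A(J,\Lambda)$ is simple and commutative, and $\mathcal B(\Gamma,I)^0_A\simeq\mathcal B(\Lambda^\perp/\Lambda,J)$.*

*(ii) $\operatorname{Aut}A$ is the character group of $\Lambda$. It acts on the local module category by functors isomorphic to the identity.*

*(iii) $A$ is generated by the $e_\lambda$ with $\lambda\in\Lambda$, and by elements $x_\beta$ of degree and weight $\beta\in\Psi_J$. A set of defining relations consists of:*

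- *the relations of $\mathbb C\Lambda$;*
- *relations $e_\lambda x_\beta\in\mathbb C^\times x_\beta e_\lambda$;*
- *relations among the $x$'s that are homogeneous of degrees $\beta+\beta'$ with $\beta,\beta'\in\Psi_J$;*
- *the relations $x_\beta^\ell=0$.*

*Proof.* (i) Evaluation at $1$ maps $A$ onto $\mathbb C\Lambda$, with nilpotent kernel. A non-zero $u$-stable ideal has non-zero image. This image is a $\Gamma$-graded ideal, hence all of $\mathbb C\Lambda$. So $A$ is simple.

On $u(\Gamma,J)$-modules the second leg of $R_\nu$ acts by zero unless $\nu\in Q_J$. The remaining terms form the $R$-matrix of $u(\Gamma,J)$. Evaluating at $1$ therefore shows that $\operatorname{Coind}_J$ is a lax braided functor on $\mathcal B(\Gamma,J)$. Thus $A$ is commutative, and coinduced $u(\Gamma,J)$-modules are local over $A(J,0)$.

By (F3), the category of $A(J,0)$-modules is $\operatorname{Rep}\mathfrak p_J$. Its subcategory $\mathcal B(\Gamma,J)$ has the dimension prescribed by (F2), so it is the whole category of local modules. It is the product of $\operatorname{Rep}u_q(\mathfrak g_J)$ and a pointed category containing $\mathbb C\Lambda$. Passing to local $\mathbb C\Lambda$-modules gives the assertion. For $\Lambda=0$ the Borel case also appears in [CLR].

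(ii) An automorphism $\psi$ is determined by the character $f\mapsto(\psi f)(1)$, and $A$ has $|\Lambda|$ characters. Hence all automorphisms come from the $\Lambda$-grading. They act only on the pointed factor and fix its simple objects. A braided autoequivalence of a pointed category with this property is trivial [JS].

(iii) We have $A=\bigoplus_\lambda A(J,0)e_\lambda$. Since all $F_i$ kill $e_\lambda$, commutativity shows that $e_\lambda$ commutes with weight vectors up to powers of $q$.

The pairing of $u^{\le0}$ with $u^{\ge0}$ identifies $A(J,0)$ with the common kernel in $u^+$ of the one-sided skew derivations indexed by $J$. This holds up to reversing the product and rescaling it by a bicharacter of the degrees. For a suitable convex order, the kernel has a basis of PBW monomials in the root vectors for $\Psi_J$, with exponents below $\ell$ [Lu2, 38.1.6 and §38.2].

The Levendorskii–Soibelman straightening relations [DP, §9] have degrees $\beta+\beta'$. Together with $x_\beta^\ell=0$ they reduce every word to such monomials, so they are defining relations. ✓

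### 4.3. The action of the adjoint group

In the rest of sections 4 and 5 we write $G=G_I$, with maximal torus $T$ and positive Borel subgroup $B$. Let $U\supset u$ be Lusztig's divided power algebra for $\mathfrak g_I$, tensored with $\mathbb C\Gamma'$. We use its finite-dimensional type 1 modules whose $\mathfrak g_I$-weights lie in $Q_I$. Tensoring with the Steinberg module shows that $\Pi$ can be chosen to be such a module.

For such modules $X,Y$, the algebra $U$ acts on $\operatorname{Hom}_u(X,Y)$ through the quantum Frobenius map. This integrates to a rational action of $G$. It respects composition and tensor products and fixes the braiding. One thus obtains the known action of $G$ on $\mathcal B=\mathcal B(\Gamma,I)$ by braided autoequivalences [AG, DEN]. The torus acts through the Hopf automorphisms that rescale $E_i$ and $F_i$ inversely.

In particular $G$ acts rationally on $\mathsf E$, $\mathsf N$ and $\omega(\mathbf 1)$. So $G\times GL(V)$ acts algebraically on $X_d$, and $G$ acts on $\mathcal M(\mathcal B)$. Let $U_i\subset U$ be the Hopf subalgebra generated by $u$ and all $E_i^{(n)}$.

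**Lemma 4.3.** *Let $A$ be a simple commutative algebra in $\mathcal B$.*

*(i) The point $[A]$ is fixed by $T$ iff $A$ has an algebra grading by $Q_I\otimes\mathbb Q$ compatible with the grading of $u$.*

*(ii) It is fixed by the root subgroup of $\alpha_i$ iff the action of $u$ extends to a $U_i$-module algebra structure with $E_i^{(\ell)}$ nilpotent. The same holds for $-\alpha_i$ and $F_i$.*

*Proof.* Let $H$ be the subgroup in question and suppose that it fixes $[A]$. The stabilizer in $H\times GL(V)$ of a point representing $A$ maps onto $H$, with finite kernel $\operatorname{Aut}A$. Its identity component is therefore a torus covering $T$, or a copy of the root subgroup. It acts on $V$, and the maps (3.1) are equivariant.

Now $A=V\otimes_{\mathsf E}\Pi$. In case (i), grade $V$ by $\ell$ times its torus weights and use the natural grading of $\Pi$. In case (ii), let $U_i$ act on $V$ through the Frobenius map. Equivariance of (3.1) says that this structure descends to $A$ and respects the unit and product. In case (ii) we also use that the flip $V\otimes\Pi\to\Pi\otimes V$ is $U_i$-linear, which follows from the coproduct of the divided powers.

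Conversely, such a structure on $A$ gives an action of $H$, or of a finite cover, on $V=\operatorname{Hom}_u(\Pi,A)$ for which (3.1) is equivariant. ✓

## 5. Classification of commutative algebras

### 5.1. Fixed points

**Lemma 5.1.** *Suppose that $[A]$ is fixed by $T$. Then there is an algebra homomorphism $\chi:A\to\mathbb C$, and it vanishes in non-zero degrees. If $[A]$ is also fixed by the root subgroup of $\alpha_i$, then $\chi\circ E_i=0$. The same holds for $-\alpha_i$ and $F_i$.*

*Proof.* Choose a linear function that is positive on the simple roots and non-zero on all non-zero degrees of $A$. It gives a decomposition $A=A_{<0}\oplus A_{=0}\oplus A_{>0}$.

Let $W\subset A$ be stable under $u^{\ge0}$ or under $u^{\le0}$. By (Q1), the braiding or its inverse maps $A\otimes W$ onto $W\otimes A$. Commutativity gives $AW=WA$. Apply this to the nilpotent subspaces $A_{>0}$ and $A_{<0}$. Both lie in the Jacobson radical of the underlying algebra of $A$.

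Let $a,b$ have degree zero and weights $\lambda,\mu$. Modulo the radical, commutativity gives
$$ab\equiv q^{(\lambda,\mu)}ba,\qquad ba\equiv q^{(\lambda,\mu)}ab .$$
Since $\ell$ is odd, either $q^{(\lambda,\mu)}=1$ or both products vanish modulo the radical. So the quotient by the radical is commutative, and $\chi$ exists.

Now let $U_i$ act, and suppose that $\chi(E_ia)\ne0$. We may take $a$ to be a weight vector of degree $-\alpha_i$. Then $a$ is nilpotent and $\chi(a)=0$. Iterating
$$\Delta E_i^{(n)}=\sum_{r+s=n}q_i^{rs}E_i^{(r)}K_i^s\otimes E_i^{(s)}$$
writes $E_i^{(n)}(a^n)$ as a sum of products $E_i^{(n_1)}a\cdots E_i^{(n_n)}a$ with $\sum n_j=n$. The coefficients are powers of $q$. Under $\chi$ only the term with all $n_j=1$ survives. Hence $\chi(E_i^{(n)}a^n)\neq0$ for every $n$, contradicting the nilpotence of $a$. ✓

**Lemma 5.2.** *A graded left coideal subalgebra $K\subset u$ containing $u^{\ge0}$ equals $\mathfrak p_J$ for some $J$.*

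*Proof.* The projection $u\to u^{\ge0}$ that kills $F_iu$ for all $i$ makes $u$ a Hopf module over $u^{\ge0}$. The action is right multiplication, and the coaction is $xb\mapsto b_{(1)}\otimes xb_{(2)}$ for $x\in u^-$ and $b\in u^{\ge0}$. Since $K$ is a Hopf submodule,
$$K=K^-\otimes u^{\ge0},\qquad K^-=K\cap u^- .$$
By (Q2), $K^-$ is stable under all $r_i$ and $r_i'$.

Put $J=\{j:F_j\in K\}$. Suppose that $K^-$ is larger than the subalgebra $u_J^-$ generated by these $F_j$. Choose a homogeneous $x\in K^-\setminus u_J^-$ of degree $-\nu$, with $\nu$ of minimal height. Then $\nu\notin Q_J$, and all $r_i(x)$ and $r_i'(x)$ lie in $u_J^-$.

Choose $j$ with $r_j(x)\ne0$. Then $\nu-\alpha_j\in Q_J$, so $j\notin J$. If $\nu\ne\alpha_j$, there is $i\in J$ with $r_i'r_j(x)\ne0$. Then $r_i'(x)\neq0$ has a degree involving $\alpha_j$, which is impossible in $u_J^-$. So $x$ is a multiple of $F_j$, contradicting $j\notin J$. ✓

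**Proposition 5.3.** *The $B$-fixed points of $\mathcal M(\mathcal B)$ are the algebras $A(J,\Lambda)$. They are pairwise non-isomorphic.*

*Proof.* Let $[A]$ be fixed by $B$, and take $\chi$ from Lemma 5.1. The map
$$A\to u^*,\qquad a\mapsto\big(x\mapsto\chi(xa)\big),$$
is a graded homomorphism of module algebras. It is injective because $A$ is simple.

Its image is graded, hence stable under conjugation by the $K_\gamma$. It is stable under right translation, and therefore also under left translation by the $K_\gamma$. Since $\chi\circ E_i=0$ for all $i$, we obtain
$$A=\bigoplus_{\lambda\in\Lambda}A_\lambda,\qquad 0\ne A_\lambda\subset M_\lambda ,$$
for some subset $\Lambda\subset\Gamma$.

A non-zero submodule of $M_\lambda$ does not vanish at $1$. As $A_\lambda$ is graded, it contains $e_\lambda$. Thus $\Lambda$ is a subgroup and $A_\lambda=A_0e_\lambda$. Commutativity of the $e_\lambda$ shows that $\Lambda$ is orthogonal to itself.

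The annihilator of $A_0$ in $u$ is a right ideal and a coideal. By the correspondence of Masuoka and Skryabin [Sk, §6], it equals $K^+u$. Here $K^+$ is the augmentation ideal of the left coideal subalgebra
$$K=\{y:(\mathrm{id}\otimes\pi)\Delta y=y\otimes\pi(1)\},$$
and $\pi:u\to A_0^*$ is the quotient map. This subalgebra is graded and contains $u^{\ge0}$. Lemma 5.2 gives $A_0=A(J,0)$ for some $J$.

For $j\in J$, the algebra $A_0$, and hence $A$, has no element of degree $\alpha_j$. So $E_je_\lambda=0$. Evaluating on $F_j$ gives $q^{2(\lambda,\alpha_j)}=1$. Thus $(J,\Lambda)$ is admissible and $A=A(J,\Lambda)$.

Conversely, $A(J,\Lambda)$ is graded. Let $U_i'\subset U_i$ be generated by $\mathfrak p_J$ and the $E_i^{(n)}$. Then $U_i=U_i'\otimes_{\mathfrak p_J}u$, so
$$A(J,\Lambda)=\operatorname{Hom}_{U_i'}(U_i,\mathbb C\Lambda),$$
where the positive divided powers act on $\mathbb C\Lambda$ by zero. This is a $U_i$-module algebra, and $E_i^{(\ell)}$ is nilpotent because it raises degrees. By Lemma 4.3 the point is $B$-fixed.

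Finally, $\Lambda$ is the set of weights of $A$ modulo its radical, and $J$ is the set of $j$ for which $F_jA$ lies in the radical. So the pair is determined by $A$. ✓

### 5.2. Deformations

**Lemma 5.4.** *If $x\in X_d$ represents $A=A(J,\Lambda)$, then*
$$\dim T_xX_d\le\dim GL(V)+|\Psi_J| .$$

*Proof.* A tangent vector gives a $u$-module algebra $\tilde A$, free over $\mathbb C[\epsilon]/(\epsilon^2)$, with $\tilde A/\epsilon\tilde A=A$. Let $\mathfrak n$ be the kernel of the $\mathfrak p_J$-linear algebra map $A\to\mathbb C\Lambda$. Then $A'=\tilde A/\epsilon\mathfrak n$ is a square-zero extension of $\mathfrak p_J$-module algebras,
$$0\to\epsilon\,\mathbb C\Lambda\to A'\to A\to0 .$$
All weights of the kernel lie in $\Lambda$. By (4.1), no root and no non-zero sum of two roots lies in $\Lambda$.

Lift the generators of Proposition 4.2(iii) to weight vectors of $A'$. The lifts $\tilde x_\beta$ are unique. Since $H^2(\Lambda,\mathbb C)=0$, the lifts $\tilde e_\lambda$ can be chosen to satisfy the relations of $\mathbb C\Lambda$. The relations of weights $\lambda+\beta$ and $\beta+\beta'$ hold automatically, because the kernel does not contain these weights. The remaining relations give
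$$\tilde x_\beta^{\,\ell}=c_\beta\,\epsilon,\qquad c_\beta\in\mathbb C .$$
This construction is natural in the square-zero base. Hence $(c_\beta)$ is a linear map $T_xX_d\to\mathbb C^{\Psi_J}$.

Suppose that all $c_\beta$ vanish. Then the lifts define a weight-preserving algebra section $\sigma:A\to A'$. Let $y$ be $E_i$ with $i\in I$, or $F_j$ with $j\in J$. The difference $y\sigma(a)-\sigma(ya)$ lies in $\epsilon\,\mathbb C\Lambda$.

For a generator $a$, this difference has weight $\lambda\pm\alpha_i$, $\beta+\alpha_i$ or $\beta-\alpha_j$. None of these lies in $\Lambda$; note that $\beta\ne\alpha_j$ because $j\in J$. So the difference vanishes on generators, and by the twisted Leibniz rule it vanishes on $A$. Thus $\sigma$ is $\mathfrak p_J$-linear.

The splitting gives a $\mathbb C[\epsilon]$-linear map of $\mathfrak p_J$-module algebras $\tilde A\to\mathbb C\Lambda\otimes\mathbb C[\epsilon]$. By adjunction we obtain a map of $u$-module algebras
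$$\tilde A\to\operatorname{Coind}_J(\mathbb C\Lambda\otimes\mathbb C[\epsilon])=A\otimes\mathbb C[\epsilon]$$
which is the identity modulo $\epsilon$. The deformation is therefore trivial, and the tangent vector is tangent to the $GL(V)$-orbit. ✓

### 5.3. Components

**Theorem 5.5.** *The connected components of $\mathcal M(\mathcal B(\Gamma,I))$ are the orbits $G\cdot[A(J,\Lambda)]\cong G/P_J$, one for each admissible pair.*

*Proof.* By Proposition 5.3, the stabilizer of $[A(J,\Lambda)]$ is a standard parabolic subgroup $P_{J'}$. For $i\notin J$, evaluation at $1$ does not vanish on $F_iA(J,\Lambda)$. By Lemma 5.1, $i\notin J'$. Hence $J'\subset J$, and the orbit has dimension at least $|\Psi_J|$.

The stabilizer in $GL(V)$ is finite. So the $G\times GL(V)$-orbit of a representing point $x$ has dimension at least $\dim GL(V)+|\Psi_J|$. By Lemma 5.4 equality holds, $x$ is a smooth point, and this orbit is open in $X_d$.

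Thus $J'=J$, and the $G$-orbit is open in $\mathcal M$. It is also closed, since $G/P_J$ is complete. It is therefore a connected component.

By Theorem A, every connected component is projective, and it is stable under the connected group $G$. By Borel's fixed point theorem it contains a $B$-fixed point, which is one of the $A(J,\Lambda)$. Distinct pairs give distinct components, because a flag variety has only one $B$-fixed point. ✓

Theorem B is the case in which $I$ is the set of all simple roots and $\Gamma=Q/\ell Q$.

## 6. Module categories

It remains to determine the equivalences $\varphi$ in Proposition 2.4. An isometry $\tau:\Gamma_1\to\Gamma_2$ mapping $I_1$ onto $I_2$ preserves the integers $(\alpha_i,\alpha_j)$, since it preserves them modulo $\ell>7$. It therefore induces an isomorphism of the quantum groups and a braided equivalence, again denoted by $\tau$. This equivalence intertwines the actions of $G_{I_1}$ and $G_{I_2}$.

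The autoequivalences of $\operatorname{Rep}u_q(\mathfrak g)$ were studied in [DEN]. We need the corresponding statement for all Levi factors, and derive it from Theorem 5.5.

**Proposition 6.1.** *Every braided equivalence $\varphi:\mathcal B(\Gamma_1,I_1)\to\mathcal B(\Gamma_2,I_2)$ is isomorphic to $g\circ\tau$, for a unique isometry $\tau$ as above and a unique $g\in G_{I_2}$.*

*Proof.* In either category let $A^+=A(\emptyset,0)$. By Proposition 4.2, its component $G/B$ consists exactly of the simple commutative algebras with trivial automorphism group and semisimple category of local modules. So $\varphi$ induces an isomorphism between the two full flag varieties.

Let $A^-=\operatorname{Hom}_{u^{\le0}}(u,\mathbb C)$. Interchanging the roles of $E$ and $F$ shows that $A^-$ lies in the same component and is fixed by the opposite Borel subgroup. Pairs of opposite flags form a dense open $G$-orbit in $(G/B)^2$. Some opposite pair is therefore mapped by $\varphi$ to an opposite pair. After composing on both sides with group elements, we may assume that $\varphi(A^\pm)\cong A^\pm$.

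We claim that the pair $(A^+,A^-)$ determines the restriction functors
$$\operatorname{Rep}u\longrightarrow\operatorname{Rep}u^{\ge0}\longrightarrow\operatorname{Rep}\mathbb C\Gamma . \tag{6.1}$$
By (F3), the first is the free module functor of $A^+$. Its central structure is given by $R$, with the leg in $u^{\ge0}$ acting on the $u^{\ge0}$-module.

The restriction of $A^-$ to $u^{\ge0}$ is $\operatorname{Hom}_{\mathbb C\Gamma}(u^{\ge0},\mathbb C)$, the algebra that (F3) attaches to the second functor. Its half-braiding from $R$ is compatible with evaluation at $1$, because that evaluation is $u^{\le0}$-invariant. So it is the half-braiding of (F3). The second functor is thus the free module functor of $A^-$, which proves the claim.

Consequently $\varphi$ intertwines the functors (6.1), through a tensor equivalence $\bar\varphi:\operatorname{Rep}\mathbb C\Gamma_1\to\operatorname{Rep}\mathbb C\Gamma_2$. The second functor in (6.1) restricts to an equivalence on local $A^+$-modules, so $\bar\varphi$ is braided. By [JS] it is isomorphic to the functor given by an isometry $\tau$, with trivial tensor structure.

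Thus $\varphi$ commutes with the forgetful tensor functors to vector spaces. By reconstruction, it comes from a Hopf isomorphism with $K_\gamma\mapsto K_{\tau\gamma}$. Apply (Q3) and compare eigenvalues under conjugation by the $K_\gamma$. We find that $\tau$ maps $I_1$ onto $I_2$, and that
$$E_i\mapsto c_iE_{\tau i},\qquad F_i\mapsto c_i^{-1}F_{\tau i}.$$
This is $\tau$ followed by an element of the torus, which proves existence.

The connected group $G_{I_2}$ fixes the classes of simple objects, whereas $\tau$ sends the simple module of highest weight $\lambda$ to that of highest weight $\tau\lambda$. So $\varphi$ determines $\tau$. It then determines $g$, because an adjoint group acts faithfully on its flag variety. ✓

*Proof of Theorem C.* By Proposition 2.4 we must list the triples $(A_1,A_2,\varphi)$. By Theorem B, the class of $A_i$ is given by a pair $(J_i,\Lambda_i)$ and a point $x_i\in G/P_{J_i}$. By Proposition 4.2, its category of local modules is equivalent to $\mathcal B(\Lambda_i^\perp/\Lambda_i,J_i)$, and automorphisms of $A_i$ do not change the class of $\varphi$. By Proposition 6.1, the classes of equivalences $\varphi$ form one $G_{J_2}$-torsor for each isometry $\tau$. ✓

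## 7. Examples and conformal field theory

Each choice of the discrete data in Theorem C gives a family depending on
$$\dim G/P_{J_1}+\dim G/P_{J_2}+\dim G_{J_2}=\dim\mathfrak g-(\operatorname{rank}\mathfrak g-|J_2|)$$
parameters.

For $\mathfrak g=\mathfrak{sl}_2$ and $\ell$ prime, every admissible $\Lambda$ is zero. The simple commutative algebras are the tensor unit and a projective line of algebras of dimension $\ell$. The module categories form one copy of $PGL_2$ and two copies of $\mathbb P^1\times\mathbb P^1$, the latter for $\tau=\pm1$. This may be compared with the lists of comodule algebras in [Mo, NSS].

**Remark 7.1.**

1. In the dictionary of [FS], Theorem A says that the categorical data for extensions, and for boundary categories, have compact moduli whenever the chiral representation category is a braided finite tensor category. In particular, a family of simple commutative algebras over a punctured smooth curve has a unique limit point in $\mathcal M(\mathcal B)$.

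2. The class of special Frobenius algebras used in [FS] is too small to see the families of Theorem B. A haploid commutative special Frobenius algebra is separable, hence exact and simple, and it contains $\mathbf 1$ as a direct summand. But $A(J,0)\subset M_0$ has simple socle. So $\mathbf 1$ is a summand of $A(J,\Lambda)$ only if $J$ contains all simple roots, which for $u_q(\mathfrak g)$ forces $\Lambda=0$. The tensor unit is therefore the only such algebra in $\operatorname{Rep}u_q(\mathfrak g)$.

3. Theorem A also applies to the categories at even roots of unity that occur for triplet vertex algebras, but Theorems B and C are proved only under (1.1). We have not determined which module categories in Theorem C satisfy the pivotality condition needed on oriented world sheets. The semisimple Wess–Zumino–Witten classification is not addressed here.
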